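\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sE}{\mathsf{E}}

\begin{document}

\title{\bf Superlinear Lower Bounds for Local Isometric Immersions of Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every Riemannian manifold can be realized inside a Euclidean space, but the number of dimensions required is unknown even for the complex projective space $\C P^n$. The standard embedding uses about $n^2$ dimensions, while the published lower bounds are linear in $n$. We show that no linear number suffices: an isometric immersion of any open subset of $\C P^n$ needs at least $n^{\sqrt2-o(1)}$ dimensions. The bound holds for ambient spaces of every signature. It extends to quaternionic projective spaces, to all Grassmannians of fixed rank and non-constant curvature, and to their non-compact duals. We obtain it by applying to the Gauss equation the planar spectral points of tensors recently constructed by OpenAI. We also construct local isometric embeddings of the same spaces into pseudo-Euclidean spaces of dimension $n^{3/2+o(1)}$. Thus, when the signature is unrestricted, the growth exponent lies between $\sqrt2$ and $3/2$.
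\end{abstract}

\section{Introduction}

The realization of an abstract metric by a submanifold is one of the oldest questions in differential geometry. An analytic Riemannian manifold of dimension $m$ embeds locally and isometrically in the Euclidean space of dimension $m(m+1)/2$ \citep{janet,cartan}. The corresponding local result for indefinite metrics is due to \citet{friedman}, and global smooth embeddings exist by the theorem of \citet{nash}. A parameter count shows that a generic metric requires a number of dimensions quadratic in $m$ \citep[see, e.g.,][]{gromov}. Such a count says nothing about a given metric, however, and the metrics of most interest in geometry are far from generic.

Symmetric spaces are the natural test cases. Many compact ones embed as orbits of linear representations \citep{kobayashi}. For several families of large rank, these embeddings use only about twice the dimension of the space. The projective spaces behave differently. Representing a line by its orthogonal projector embeds $\C P^n$ in dimension $n(n+2)$ and $\HH P^n$ in dimension $n(2n+3)$ \citep{tai}. These numbers are quadratic in the dimension of the manifold.

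Lower bounds are usually derived from the Gauss equation. The arguments of \citet{chern} and \citet{otsuki} show that a negatively curved manifold of dimension $m$ needs at least $2m-1$ dimensions. \citet{ak1984} studied the Gauss equation systematically for symmetric spaces, and \citet{ak2004} proved that the standard embeddings of the quaternionic and Cayley projective planes have the least possible dimension. For general $n$, the best published bounds that we know of are those of \citet{ak2006}: an open subset of $\C P^n$ needs at least $4n-2$ dimensions, and an open subset of $\HH P^n$ needs at least $8n-3$. Such arguments typically exploit a kernel or a zero of the second fundamental form, and neither need exist once the codimension exceeds the dimension. They leave open whether the projective spaces admit local isometric immersions in a linear number of dimensions.

Recently, a new tool has become available in the theory of tensors. Spectral points, introduced by \citet{strassen}, are numerical invariants that share the formal properties of matrix rank. Examples beyond the ranks of flattenings were found by \citet{cvz}. \citet{openai} constructed spectral points that reproduce Euclidean distances in the plane. \citet{liuzhou} used them to bound the stabilizer rank of magic states, and one step of their proof compares pairings along the diagonals of a rectangle with pairings along its sides.

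Here, we bring these invariants to bear on isometric immersions. The Gauss equation writes the curvature tensor as a sum of two parts, which have low rank with respect to two of the three ways of pairing four arguments. The curvature of $\C P^n$ contains a term that follows the third pairing. When the four arguments are placed at the corners of a square, this term runs along the diagonals, whereas each part of the Gauss equation can be carried by a shorter tree unless the codimension is large.

We make three contributions. First, we show that local isometric immersions of $\C P^n$ and $\HH P^n$ require $n^{\sqrt2-o(1)}$ dimensions, which answers the above question in the negative. Second, we give a pointwise curvature criterion for this bound. It is independent of the signature of the ambient space, and it covers Grassmannians, Heisenberg groups and projective varieties of small codimension. Third, we show that $n^{3/2+o(1)}$ dimensions suffice for projective spaces and Grassmannians of fixed rank if an indefinite signature is allowed. The lower bounds rest on the theorem of \citet{openai}, which is a recent preprint; we state it precisely and do not reprove it. The upper bound does not depend on it. We do not determine the exact exponent.

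The rest of the paper proceeds as follows. Section 2 sets up the problem. Section 3 gives two algebraic results on four-linear forms. Section 4 presents the lower bounds and Section 5 the upper bound. Section 6 lists some remaining questions. Complete proofs are collected in the \emph{Supplemental Materials}.

\section{Problem Formulation}

\subsection{The Gauss Equation}

Let $\R^{p,q}$ denote $\R^{p+q}$ with a constant non-degenerate metric of signature $(p,q)$. All immersions are assumed to be of class $C^3$. For a Riemannian manifold $(M,g)$, let $N(M)$ be the least value of $p+q$ such that some non-empty open subset of $M$ has an isometric immersion into $\R^{p,q}$. Let $N_+(M)$ be the same minimum subject to $q=0$. Clearly,
\[
N(M)\le N_+(M),
\]
and neither number changes when $g$ is multiplied by a positive constant. The difference $N_+(M)-\dim M$ is known as the class number of $M$.

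For a bilinear form $b$, we abbreviate $b(x_i,x_j)$ by $b_{ij}$. For a four-linear form $T(x_1,x_2,x_3,x_4)$, let $\rk_{13}(T)$ be the least $s$ for which there are bilinear forms $a^i,b^i$ with
\[
T=\sum_{i=1}^s a^i_{13}\,b^i_{24}.
\]
This is the rank of $T$ as a matrix whose rows are indexed by the first and third arguments. The ranks $\rk_{12}(T)$ and $\rk_{14}(T)$ are defined similarly.

We write the curvature tensor $R$ with the sign for which $R(x,y,x,y)$ is the sectional curvature of an orthonormal pair $x,y$. Consider an isometric immersion of $M$ into $\R^{p,q}$ with codimension $s$. The normal spaces are non-degenerate because the tangent spaces are positive definite. At a given point, let $h^1,\dots,h^s$ be the components of the second fundamental form in an orthonormal basis of the normal space, and let $\sigma_i=\pm1$ be the signs of the basis vectors. The Gauss equation is
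\begin{equation}\label{gauss}
R=\sum_{i=1}^s\sigma_i\,h^i_{13}h^i_{24}-\sum_{i=1}^s\sigma_i\,h^i_{14}h^i_{23}.
\end{equation}

\subsection{The Model Spaces}

Let $\F\in\{\R,\C,\HH\}$ and $\varepsilon\in\{1,-1\}$. We denote by $G^{1}_{k,n}(\F)$ the Grassmannian of $k$-planes in $\F^{n+k}$, and by $G^{-1}_{k,n}(\F)$ its non-compact dual. Both spaces are homogeneous. On the domain
\[
\mathcal U=\{Z\in\F^{n\times k}: I+\varepsilon Z^*Z \text{ is positive definite}\},
\]
their standard metric is
\[
g=\operatorname{Re}\tr\left[(I+\varepsilon Z^*Z)^{-1}\,dZ^*\,(I+\varepsilon ZZ^*)^{-1}\,dZ\right].
\]
The domain $\mathcal U$ is a dense open chart if $\varepsilon=1$, and it is the whole space if $\varepsilon=-1$. Put $A=(I+\varepsilon Z^*Z)^{-1}$ and $\Theta=Z^*dZ$. Since $(I+\varepsilon ZZ^*)^{-1}=I-\varepsilon ZAZ^*$, the metric has the representation
\begin{equation}\label{metric}
g=\operatorname{Re}\tr\left[A\,dZ^*dZ\right]-\varepsilon\operatorname{Re}\tr\left[A\,\Theta^*A\,\Theta\right].
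\end{equation}

The case $k=1$ gives the projective and hyperbolic spaces. For $(\F,k)=(\R,1)$ the curvature is constant and $N(M)=n+1$ when $n\ge2$. For $(\F,k)=(\C,1)$, with K\"ahler form $\omega$, the curvature tensor is \citep[Chapter IX]{kn}
\begin{equation}\label{curv}
R=\varepsilon\left(g_{13}g_{24}+\omega_{13}\omega_{24}-g_{14}g_{23}-\omega_{14}\omega_{23}+2\,\omega_{12}\omega_{34}\right).
\end{equation}
The first four terms are of the kind that appears in \eqref{gauss}. The last term is the source of the obstruction.

\section{Decompositions of the Crossing Form}

For $x_1,\dots,x_4$ in $\R^m$ or $\C^m$, define the crossing form
\[
\Pi_m(x_1,x_2,x_3,x_4)=(x_1\cdot x_2)(x_3\cdot x_4),
\]
where the dot product is bilinear. It has $\rk_{12}(\Pi_m)=1$ and $\rk_{13}(\Pi_m)=\rk_{14}(\Pi_m)=m^2$. For $m\ge2$, let
\[
\ell(m)=m^{\sqrt2}\;2^{-3\sqrt{\log_2 m}},
\]
so that $\ell(m)=m^{\sqrt2-o(1)}$.

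\subsection{A Lower Bound}

The following proposition is the algebraic core of our lower bounds.

\begin{Proposition}\label{prop:lower}
Let $m\ge2$, and suppose that $\Pi_m=T+T'$ over $\C$, with $\rk_{13}(T)\le s$ and $\rk_{14}(T')\le s$. Then $s\ge\ell(m)$.
\end{Proposition}

\begin{Remark}
The exponent has a geometric meaning. Draw the two factors of $\Pi_m$ as the diagonals of a square, with cost $\log m$ per unit length. The form $T$ can be drawn as a tree, by splitting the center of the square into two junctions joined by an edge of cost $\log s$ per unit length. At each junction two nearly perpendicular edges meet, and the sum of two perpendicular unit vectors has length $\sqrt2$. Hence the splitting lowers the total cost whenever $\log s<\sqrt2\log m$.
\end{Remark}

Proposition \ref{prop:lower} also applies to the sum-of-squares problem of Hurwitz, which is discussed in \citet{hwy}.

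\begin{Corollary}\label{cor:hurwitz}
If $(x\cdot x)(y\cdot y)=\sum_{i=1}^s f^i(x,y)^2$ for bilinear forms $f^i$ on $\C^m\times\C^m$, with $m\ge2$, then $s\ge\ell(m)$.
\end{Corollary}

Indeed, polarization in $x$ and in $y$ gives $2\Pi_m=\sum_i f^i_{13}f^i_{24}+\sum_i f^i_{14}f^i_{23}$. Because this is a short deduction from \citet{openai}, it may well have been noticed by others, and we claim no priority for it or for the equivalent algebraic formulations.

\subsection{An Upper Bound}

A decomposition as in Proposition \ref{prop:lower} does not by itself solve the Gauss equation, because the forms $h^i$ must be symmetric. It turns out to be enough to control the third rank as well.

\begin{Proposition}\label{prop:upper}
There is an absolute constant $C$ such that, for every $m\ge2$, some real four-linear form $T$ satisfies
\[
\max\{\rk_{12}(T),\ \rk_{13}(T),\ \rk_{14}(T-\Pi_m)\}\le C\,m^{3/2}(\log m)^3.
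\]
\end{Proposition}

The closest earlier work that we know of is the subquadratic complex sum-of-squares formula of \citet{hrubes}. Our construction is different: it uses the identity of \citet{borcherds} for vertex algebras, together with the growth of the partition function.

\begin{Remark}\label{rem:sharp}
If $\rk_{12}(T)$ is left unrestricted, Lemma \ref{lem:two} with $\mu=\nu$ gives the bound $m^{\sqrt2+o(1)}$ for the other two ranks. Therefore, the exponent in Proposition \ref{prop:lower} cannot be increased.
\end{Remark}

\section{Lower Bounds on the Immersion Dimension}

We begin with a criterion that involves the curvature at a single point.

\begin{Theorem}\label{thm:criterion}
Let $(M,g)$ be a Riemannian manifold and $x\in M$. Assume that (i) $V\subset T_xM$ is a subspace of dimension $m\ge2$ with a non-degenerate bilinear form $\omega$, and (ii) the restriction of the curvature tensor to $V$ equals
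\[
c\,\omega_{12}\omega_{34}+S+S',
\]
where $c\ne0$, $\rk_{13}(S)\le r$ and $\rk_{14}(S')\le r$. Then every isometric immersion of a neighborhood of $x$ into any $\R^{p,q}$ has codimension at least $\ell(m)-r$. Every conformal immersion has codimension at least $\ell(m)-r-2$.
\end{Theorem}

The next theorem is our main result.

\begin{Theorem}\label{thm:main}
Let $M=G^\varepsilon_{k,n}(\F)$, with $n\ge2$ and $(\F,k)\ne(\R,1)$. Put $n'=n$ if $\F\in\{\C,\HH\}$, and $n'=\lfloor n/2\rfloor$ if $\F=\R$. Then
\[
N_+(M)\ge N(M)\ge\ell(2n').
\]
In particular, an isometric immersion of a non-empty open subset of $\C P^n$ or $\HH P^n$, or of the complex or quaternionic hyperbolic space of dimension $n$ over $\F$, requires at least $n^{\sqrt2-o(1)}$ ambient dimensions.
\end{Theorem}

\begin{Remark}
For fixed $k$, the dimension of $M$ is proportional to $n$. Hence a family of Grassmannians of fixed rank has local isometric immersions in linear dimension if and only if its curvature is constant. The result is asymptotic. We have not optimized the factor $2^{-3\sqrt{\log_2m}}$, and our bound exceeds those of \citet{ak2006} only for very large $n$.
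\end{Remark}

The criterion does not require homogeneity, as the following corollary shows.

\begin{Corollary}\label{cor:variety}
Let $X$ be a complex submanifold of $\C P^{n+c}$ of complex dimension $n\ge1$, with the induced metric. Then $N(X)\ge\ell(2n)+2n-2c-2$. Consequently, every smooth complex projective variety of dimension $n$ carries a K\"ahler metric with $N(X)\ge\ell(2n)-4$.
\end{Corollary}

\noindent\textbf{Example 1:} Consider the Heisenberg group $\R^{2n}\times\R$ with the left-invariant metric
\[
|dz|^2+\left(dt-\tfrac12\omega(z,dz)\right)^2,
\]
where $\omega$ is the standard symplectic form. The projection onto $\R^{2n}$ is a Riemannian submersion. By the formula of \citet{oneill}, the curvature tensor on a horizontal space is
\[
-\tfrac14\left(\omega_{13}\omega_{24}-\omega_{14}\omega_{23}+2\,\omega_{12}\omega_{34}\right).
\]
Theorem \ref{thm:criterion} applies with $m=2n$ and $r=1$, so the codimension is at least $\ell(2n)-1$. Thus, adding the square of a single linear one-form to a flat metric can already force a superlinear codimension.

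\section{Embeddings in Indefinite Signature}

Next, we show that Theorem \ref{thm:main} is not far from optimal when the signature is free.

\begin{Theorem}\label{thm:upper}
For every $k$ there is a constant $C_k$ with the following property. For all $n\ge2$, $\F$ and $\varepsilon$, the domain $\mathcal U\subset G^\varepsilon_{k,n}(\F)$ has a smooth isometric embedding into $\R^{r,r}$, for some $r\le C_k\,n^{3/2}(\log n)^3$.
\end{Theorem}

For the non-compact spaces, this embedding is global. Combining Theorems \ref{thm:main} and \ref{thm:upper} gives the following two-sided estimate.

\begin{Corollary}\label{cor:both}
Fix $\varepsilon$ and $(\F,k)\ne(\R,1)$. Then, as $n\to\infty$,
\[
n^{\sqrt2-o(1)}\le N\left(G^\varepsilon_{k,n}(\F)\right)\le n^{3/2+o(1)}.
\]
\end{Corollary}

\begin{Remark}
Theorem \ref{thm:upper} produces actual embeddings, and not merely solutions of \eqref{gauss}. Hence no argument that ignores the signature can prove an exponent above $3/2$, even if it also uses the Codazzi and Ricci equations.
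\end{Remark}

\section{Conclusion}

We have shown that the complex and quaternionic projective spaces have no local isometric immersions in a linear number of dimensions. The obstruction is algebraic, it is visible at a single point, and it persists for conformal immersions and for all ambient signatures. In indefinite signature, the growth exponent is confined to the interval $[\sqrt2,3/2]$.

Several questions remain. The first is the exact exponent of $N(\C P^n)$. By Remark \ref{rem:sharp}, a better lower bound would have to use more than the two ranks in Proposition \ref{prop:lower}, for instance the symmetry of the second fundamental form. The second is the order of growth of $N_+(\C P^n)$. Our proof makes no use of positivity, so the Euclidean exponent could be larger. Finally, it would be interesting to know whether the bound holds for all K\"ahler metrics whose holomorphic sectional curvature is sufficiently pinched. This would call for a version of Proposition \ref{prop:lower} that tolerates small errors.

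\clearpage
\setcounter{section}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\numberwithin{equation}{section}
\numberwithin{Theorem}{section}
\numberwithin{Lemma}{section}

\begin{center}
{\Large\bf Supplemental Materials}
\end{center}

Sections \ref{s:lower} and \ref{s:upper} prove the two propositions of Section 3. Section \ref{s:geom} proves the results of Section 4, and Section \ref{s:embed} proves Theorem \ref{thm:upper}.

\section{Proof of Proposition \ref{prop:lower}}\label{s:lower}

Let $J$ be a finite set of sites. A tensor on $J$ is an element of $\bigotimes_{x\in J}V_x$, where the $V_x$ are finite-dimensional complex vector spaces. A tensor $U$ is a restriction of $U'$ if it is obtained from $U'$ by applying a linear map at each site. Direct sums and tensor products are formed site by site.

A spectral point on $J$ is a non-negative function $\phi$ on these tensors with the following properties. It equals $1$ on the unit scalar tensor, it is additive under direct sums, it is multiplicative under tensor products, and $\phi(U)\le\phi(U')$ whenever $U$ is a restriction of $U'$.

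For distinct $x,y\in J$, let $\sE_m(x,y)=\sum_{i=1}^m e_i\otimes e_i$, with the space $\C^m$ at $x$ and at $y$, and the space $\C$ at every other site. We quote the following result in the form given in Theorem A of \citet{liuzhou}, omitting a compatibility clause that we do not need.

\begin{Theorem}[Theorem 1.1 in \citealt{openai}]\label{thm:planar}
Let $J\subset\R^2$ be a finite set that is not contained in a line, and let $W$ be half the perimeter of its convex hull. There is a spectral point $\phi$ on $J$ such that
\[
\phi(\sE_2(x,y))=2^{\|x-y\|/W}\quad\text{for all distinct }x,y\in J.
\]
\end{Theorem}

We use two standard consequences. First, $U+U'$ is a restriction of $U\oplus U'$, so
\begin{equation}\label{subadd}
\phi(U+U')\le\phi(U)+\phi(U').
\end{equation}
Second, $\sE_m^{\otimes t}$ is isomorphic to $\sE_{m^t}$, and $\sE_m$ is a restriction of $\sE_{m'}$ for $m\le m'$. Comparing $m^t$ with the neighboring powers of $2$ and letting $t\to\infty$ yields
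\begin{equation}\label{edge}
\phi(\sE_m(x,y))=m^{\|x-y\|/W}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Note that $s\ge1$, as $\Pi_m\neq0$. Fix $0<\tau\le1$, and let $J$ consist of the eight points
\begin{gather*}
z_1=(1,1),\qquad z_2=(-1,-1),\qquad z_3=(1,-1),\qquad z_4=(-1,1),\\
u_\pm=(\pm\tau,0),\qquad v_\pm=(0,\pm\tau).
\end{gather*}
The convex hull is a square of side $2$, so $W=4$. Let $\phi$ be given by Theorem \ref{thm:planar}. We regard a four-linear form as a tensor on $J$, with its $j$th argument at $z_j$ and the space $\C$ at the four other sites.

The crossing form is $\sE_m(z_1,z_2)\otimes\sE_m(z_3,z_4)$, and each diagonal has length $2\sqrt2$. By \eqref{edge},
\[
\phi(\Pi_m)=m^{\sqrt2}.
\]

Write $T=\sum_{i=1}^s a^i_{13}b^i_{24}$, and consider the tensor
\[
U=\sE_m(z_1,u_+)\otimes\sE_m(z_3,u_+)\otimes\sE_s(u_+,u_-)\otimes\sE_m(z_2,u_-)\otimes\sE_m(z_4,u_-).
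\]
The space at each of $u_+$ and $u_-$ is $\C^m\otimes\C^m\otimes\C^s$. Apply the functional $e_j\otimes e_l\otimes e_i\mapsto a^i(e_j,e_l)$ at $u_+$, and the functional $e_j\otimes e_l\otimes e_i\mapsto b^i(e_j,e_l)$ at $u_-$. The result is $T$, so $T$ is a restriction of $U$.

The four outer edges of $U$ have length $\lambda=\sqrt{1+(1-\tau)^2}$, and the inner edge has length $2\tau$. Therefore,
\[
\phi(T)\le\phi(U)=m^{\lambda}s^{\tau/2}.
\]
The same bound holds for $T'$, on joining $z_1,z_4$ to $v_+$ and $z_2,z_3$ to $v_-$. By \eqref{subadd},
\begin{equation}\label{key}
m^{\sqrt2}\le2\,m^{\lambda}s^{\tau/2}.
\end{equation}

Now $\lambda^2=2(1-\tau+\tau^2/2)$, and
\[
\left(1-\frac\tau2+\frac{\tau^2}4\right)^2-\left(1-\tau+\frac{\tau^2}2\right)=\frac{\tau^2}4\left(1-\frac\tau2\right)^2\ge0.
\]
Hence $\lambda\le\sqrt2\,(1-\tau/2+\tau^2/4)$. Put $L=\log_2m\ge1$. Taking logarithms in \eqref{key} gives
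\[
\log_2s\ge\sqrt2\,L-\frac{\tau L}{\sqrt2}-\frac2\tau.
\]
With $\tau=L^{-1/2}$, the right-hand side is at least $\sqrt2\,L-3\sqrt L$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop:upper}}\label{s:upper}

We first recall the Heisenberg vertex algebra. Let $\mathcal F=\R[t_1,t_2,\dots]$, where $t_i$ has weight $i$. Its homogeneous component $\mathcal F_\mu$ has dimension $P(\mu)$, the number of partitions of $\mu$. We set $\mathcal F_\mu=0$ for $\mu<0$.

For $l\ge1$, let $\alpha_{-l}$ be multiplication by $t_l$, and let $\alpha_l=l\,\partial/\partial t_l$. Put $\alpha(z)=\sum_{l\ne0}\alpha_lz^{-l-1}$. For a monomial $a=t_{i_1}\cdots t_{i_k}$, define operators $a_{(i)}$ on $\mathcal F$ by
\[
\sum_{i\in\mathbb Z}a_{(i)}z^{-i-1}=\;:\prod_{j=1}^k\frac{\partial_z^{\,i_j-1}\alpha(z)}{(i_j-1)!}:\;,
\]
where the colons indicate that all derivatives $\alpha_l$, $l>0$, are moved to the right of all multiplications. The definition is extended linearly in $a$. For $a=1$ the product is empty, so $1_{(-1)}$ is the identity. If $a\in\mathcal F_\mu$, then
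\begin{equation}\label{weights}
a_{(i)}\mathcal F_\nu\subset\mathcal F_{\mu+\nu-i-1}.
\end{equation}

The following formula is a special case of the Borcherds identity. It is usually stated over $\C$, but all the structure constants here are rational.

\begin{Theorem}[\citealt{borcherds}; Sections 3.5 and 4.8 in \citealt{kac}]\label{thm:borcherds}
For $a,b,c\in\mathcal F$ and every integer $r\ge0$,
\[
(a_{(r)}b)_{(-1)}c=\sum_{i=0}^r(-1)^i\binom ri\left[a_{(r-i)}\left(b_{(i-1)}c\right)-(-1)^r\,b_{(r-1-i)}\left(a_{(i)}c\right)\right].
\]
\end{Theorem}

For $a,b\in\mathcal F_\mu$ with $\mu\ge1$, the element $a_{(2\mu-1)}b$ lies in $\mathcal F_0=\R$, by \eqref{weights}. Denote this number by $\langle a,b\rangle$.

\begin{Lemma}\label{lem:nondeg}
The bilinear form $\langle\cdot,\cdot\rangle$ on $\mathcal F_\mu$ is non-degenerate.
\end{Lemma}

\begin{proof}
The part of $\partial_z^{\,i-1}\alpha(z)/(i-1)!$ that consists of derivatives is
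\[
(-1)^{i-1}\sum_{l\ge1}C_{il}\,z^{-i-l}\frac{\partial}{\partial t_l},\qquad C_{il}=\frac{(i+l-1)!}{(i-1)!\,(l-1)!}.
\]
A normally ordered term that contains a multiplication produces a polynomial without constant term, so it does not contribute to $\langle a,b\rangle$. Hence monomials with different numbers of factors are orthogonal. For $a=t_{i_1}\cdots t_{i_k}$ and $b=t_{l_1}\cdots t_{l_k}$ in $\mathcal F_\mu$, we get
\[
\langle a,b\rangle=(-1)^{\mu-k}\sum_{\sigma\in S_k}\prod_{j=1}^kC_{i_j,\,l_{\sigma(j)}}.
\]

The matrix $(C_{il})$ is the Gram matrix of the linearly independent functions $x^{i-1}/(i-1)!$ in $L^2((0,\infty),xe^{-x}dx)$. It therefore defines an inner product on the span of the $t_i$, and the above permanent is the induced inner product on the $k$th symmetric power. Thus $\mathcal F_\mu$ is an orthogonal direct sum of subspaces, indexed by $k$, on each of which the form is definite.
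\end{proof}

\begin{Lemma}\label{lem:two}
Let $\mu,\nu\ge1$. On $\mathcal F_\mu\times\mathcal F_\mu\times\mathcal F_\nu\times\mathcal F_\nu^*$, define $\Pi^0(a,b,c,\xi)=\langle a,b\rangle\,\xi(c)$. Then $\Pi^0=T^0+T^1$, where both $\rk_{13}(T^0)$ and $\rk_{14}(T^1)$ are at most
\[
\rho=\sum_{j=0}^{\mu+\nu}P(j).
\]
\end{Lemma}

\begin{proof}
Take $r=2\mu-1$ in Theorem \ref{thm:borcherds}. The left-hand side becomes $\langle a,b\rangle c$, and $r$ is odd. Applying $\xi$ gives $\Pi^0=T^0+T^1$, with
\begin{align*}
T^0&=\sum_{i=0}^r(-1)^i\binom ri\,\xi\left(b_{(r-1-i)}(a_{(i)}c)\right),\\
T^1&=\sum_{i=0}^r(-1)^i\binom ri\,\xi\left(a_{(r-i)}(b_{(i-1)}c)\right).
\end{align*}
The form $T^0$ depends on the pair $(a,c)$ linearly through the vector $(a_{(i)}c)_{0\le i\le r}$. By \eqref{weights}, this vector lies in $\bigoplus_i\mathcal F_{\mu+\nu-1-i}$, which has dimension at most $\rho$. Hence $\rk_{13}(T^0)\le\rho$. Likewise, $T^1$ depends on $(b,c)$ through a vector in $\bigoplus_i\mathcal F_{\mu+\nu-i}$, so $\rk_{14}(T^1)\le\rho$.
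\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $j$ be the least positive integer with $P(16j)\ge m$. Apply Lemma \ref{lem:two} with $\mu=9j$ and $\nu=16j$, and put $w=\lceil P(16j)/P(9j)\rceil$.

Replace the first two spaces by $\mathcal F_\mu\otimes\R^w$, and extend the forms by
\begin{align*}
\widetilde\Pi(a\otimes e,\,b\otimes e',\,c,\,\xi)&=(e\cdot e')\,\Pi^0(a,b,c,\xi),\\
\widetilde T(a\otimes e,\,b\otimes e',\,c,\,\xi)&=(e\cdot e')\,T^0(a,b,c,\xi).
\end{align*}
Then $\rk_{13}(\widetilde T)\le w\rho$ and $\rk_{14}(\widetilde T-\widetilde\Pi)\le w\rho$. Moreover, $\widetilde T$ depends on its first two arguments only through their contraction over $\R^w$, which lies in $\mathcal F_\mu\otimes\mathcal F_\mu$. Hence $\rk_{12}(\widetilde T)\le P(9j)^2$.

By Lemma \ref{lem:nondeg}, $\widetilde\Pi$ is a product of two non-degenerate pairings, each of dimension at least $m$. Choosing $m$ vectors and $m$ dual vectors for each pairing gives linear maps from $\R^m$ into the four spaces that pull $\widetilde\Pi$ back to $\Pi_m$. Let $T$ be the pullback of $\widetilde T$. None of the three ranks increases under this pullback.

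It remains to estimate the ranks. By \citet{hr},
\[
P(i)\sim\frac{\exp\left(\pi\sqrt{2i/3}\right)}{4\sqrt3\,i}\qquad(i\to\infty).
\]
With $\kappa=\pi\sqrt{2j/3}$, the numbers $P(9j)$, $P(16j)$ and $P(25j)$ are therefore within absolute constant factors of $e^{3\kappa}/j$, $e^{4\kappa}/j$ and $e^{5\kappa}/j$, respectively. It follows that
\[
w=O(e^{\kappa}),\qquad\rho\le(25j+1)P(25j)=O(e^{5\kappa}),\qquad P(9j)^2=O(e^{6\kappa}).
\]
All three ranks are thus $O(e^{6\kappa})$.

Finally, the ratio $P(16j)/P(16j-16)$ is bounded, so the minimality of $j$ gives $P(16j)=O(m)$. Hence $e^{4\kappa}=O(jm)$ and $j=O((\log m)^2)$. We conclude that $e^{6\kappa}=O(m^{3/2}(\log m)^3)$.
\end{proof}

\section{Proofs of the Results in Section 4}\label{s:geom}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Consider an isometric immersion of codimension $s$. Restricting \eqref{gauss} to $V$ and using assumption (ii) gives
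\[
c\,\omega_{12}\omega_{34}=\Big(\sum_{i=1}^s\sigma_ih^i_{13}h^i_{24}-S\Big)+\Big(-\sum_{i=1}^s\sigma_ih^i_{14}h^i_{23}-S'\Big).
\]
The first bracket has $\rk_{13}\le s+r$, and the second has $\rk_{14}\le s+r$. Since $c\ne0$ and $\omega$ is non-degenerate, separate changes of basis in the four arguments turn the left-hand side into $\Pi_m$. They do not affect the ranks. After complexification, Proposition \ref{prop:lower} gives $s+r\ge\ell(m)$.

A conformal immersion is an isometric immersion for a metric $e^{2f}g$, with $f$ of class $C^2$. The curvature tensor of this metric has the form
\[
e^{2f}\left(R+g_{13}B_{24}+B_{13}g_{24}-g_{14}B_{23}-B_{14}g_{23}\right)
\]
for a symmetric bilinear form $B$. It therefore satisfies assumption (ii) with $r+2$ in place of $r$, and the second claim follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $M=G^\varepsilon_{1,n}(\C)$, for any $n\ge1$. By \eqref{curv}, Theorem \ref{thm:criterion} applies at every point, with $V$ the whole tangent space, $m=2n$, $c=2\varepsilon$ and $r=2$. Hence
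\begin{equation}\label{cpn}
N\left(G^\varepsilon_{1,n}(\C)\right)\ge2n+\ell(2n)-2\ge\ell(2n).
\end{equation}
By \eqref{metric}, the metric of this space is
\[
g_0=\frac{|dz|^2}{1+\varepsilon|z|^2}-\varepsilon\,\frac{|z^*dz|^2}{(1+\varepsilon|z|^2)^2}.
\]

In the general case, homogeneity allows us to assume that the immersed open set contains $Z=0$. The restriction of an isometric immersion to a submanifold is isometric for the induced metric. By \eqref{cpn}, it thus suffices to find a submanifold through $0$ whose induced metric is a constant multiple of $g_0$ on $\C^{n'}$.

If $\F=\C$ or $\F=\HH$, take $Z=(z,0,\dots,0)$ with $z\in\C^n$. Then \eqref{metric} reduces to $g_0$.

If $\F=\R$ and $k\ge2$, identify $\C^{n'}$ with $\R^{2n'}\subset\R^n$, and let $\mathsf J$ denote multiplication by $\sqrt{-1}$. Take $Z=(z,\mathsf Jz,0,\dots,0)$. The matrices $dZ^*dZ$ and $\Theta$ vanish outside their upper left $2\times2$ blocks. The matrix $A$ is diagonal, and equals $(1+\varepsilon|z|^2)^{-1}I_2$ on that block. Furthermore,
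\[
\tr[dZ^*dZ]=2|dz|^2,\qquad\tr[\Theta^*\Theta]=2(z\cdot dz)^2+2(\mathsf Jz\cdot dz)^2=2|z^*dz|^2.
\]
Hence \eqref{metric} reduces to $2g_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:variety}]
The real codimension of $X$ in $\C P^{n+c}$ is $2c$. By the Gauss equation for this inclusion, the curvature tensor of $X$ is the restriction of \eqref{curv}, plus $2c$ terms of each of the two kinds in \eqref{gauss}. The K\"ahler form is non-degenerate on the complex subspace $T_xX$. Theorem \ref{thm:criterion} applies with $m=2n$ and $r=2c+2$, which proves the first claim. For the second, recall that a smooth projective variety of dimension $n$ embeds in $\C P^{2n+1}$, and take $c=n+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{s:embed}

Let $G$ be a smooth symmetric covariant $2$-tensor on an open subset of $\R^m$. Define its length $\len(G)$ as the least $r$ such that
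\[
G=\sum_{i=1}^rdu_i\,dv_i
\]
for smooth functions $u_i,v_i$, with $\len(G)=\infty$ if there is no such representation. Products of one-forms are symmetric products throughout.

The length is subadditive, and it does not increase under multiplication by constants or under pullback. A tensor with constant coefficients has length at most $m$. The next lemma is the classical device of passing to the light cone.

\begin{Lemma}\label{lem:conformal}
For every smooth function $f$, we have $\len(fG)\le2\len(G)+2$.
\end{Lemma}

\begin{proof}
If $G=\sum_idu_i\,dv_i$, then the product rule gives
\[
f^2G=\sum_id(fu_i)\,d(fv_i)-df\;d\Big(f\sum_iu_iv_i\Big).
\]
Hence $\len(f^2G)\le\len(G)+1$. Now write $f=\left(\frac{f+1}2\right)^2-\left(\frac{f-1}2\right)^2$.
\end{proof}

\begin{Lemma}\label{lem:product}
Suppose that a real four-linear form $T$ on $\R^m$ has $\rk_{12}(T)$, $\rk_{13}(T)$ and $\rk_{14}(T-\Pi_m)$ all at most $s$. Then, for any real $m\times m$ matrices $B$ and $B'$,
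\[
\len\left((Bz\cdot dz)\,(B'z\cdot dz)\right)\le3s+4m.
\]
\end{Lemma}

\begin{proof}
We work on $\R^{4m}$, with coordinates $y=(x_1,x_2,x_3,x_4)$. Call a tensor elementary if it has the form $\sum_{\beta=1}^{4m}dw_\beta\,dy_\beta$ for smooth functions $w_\beta$. Elementary tensors form a vector space, and each has length at most $4m$.

For a four-linear form $Q$ and $j\ne l$, let $Q^{jl}$ be the symmetric $2$-tensor obtained by replacing $x_j$ and $x_l$ with $dx_j$ and $dx_l$. For example, $Q^{24}=Q(x_1,dx_2,x_3,dx_4)$. For each $j$, the tensor
\[
K_j(Q)=\sum_{l\ne j}Q^{jl}=\sum_{\beta=1}^md\left(\frac{\partial Q}{\partial x_{j,\beta}}\right)dx_{j,\beta}
\]
is elementary. So is $H(Q)=\sum_{j<l}Q^{jl}=\frac12\sum_jK_j(Q)$.

Write $T=\sum_{i=1}^sa^i_{13}b^i_{24}$, and regard the factors as functions on $\R^{4m}$. Then
\[
\sum_id(a^i_{13})\,d(b^i_{24})=T^{12}+T^{14}+T^{23}+T^{34}=H(T)-T^{13}-T^{24},
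\]
so this tensor has length at most $s$. Put $\Pi=\Pi_m$ and $T'=T-\Pi$. The other two rank bounds show in the same way that
\[
H(T)-T^{12}-T^{34}\qquad\text{and}\qquad H(T')-(T')^{14}-(T')^{23}
\]
have length at most $s$. The sum of the three tensors is
\[
D=H(T)+H(T')+\Pi^{14}+\Pi^{23},\qquad\len(D)\le3s.
\]

In addition,
\[
2\left(\Pi^{14}-\Pi^{23}\right)=K_1(\Pi)+K_4(\Pi)-K_2(\Pi)-K_3(\Pi)
\]
is elementary. Hence $2\Pi^{14}-D$ is elementary, and $\len(\Pi^{14})\le3s+4m$. Since
\[
\Pi^{14}=(x_2\cdot dx_1)(x_3\cdot dx_4),
\]
pulling back by $z\mapsto(z,Bz,B'z,z)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Identify $\F^{n\times k}$ with $\R^m$, where $m\le4kn$, and write $z$ for the real coordinates of $Z$. The real components of the entries of $dZ^*dZ$ are at most $4k^2$ tensors with constant coefficients. The real components of the entries of $\Theta=Z^*dZ$ are at most $4k^2$ one-forms of the type $Bz\cdot dz$.

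The entries of $A$ are smooth on $\mathcal U$. By \eqref{metric}, $g$ is therefore a linear combination, with smooth coefficients, of at most $4k^2$ constant tensors and at most $16k^4$ products of two such one-forms. Proposition \ref{prop:upper} and Lemmas \ref{lem:conformal} and \ref{lem:product} give
\[
\len(g)\le4k^2(2m+2)+16k^4\left(6C\,m^{3/2}(\log m)^3+8m+2\right).
\]
For fixed $k$, this is $O(n^{3/2}(\log n)^3)$.

Write $g=\sum_{i=1}^{r_0}du_i\,dv_i$ with $r_0=\len(g)$, and set $u=(u_i)$, $v=(v_i)$ and $r=r_0+m$. Consider the map
\[
z\longmapsto\left(\frac{u+v}2,\ z\ ;\ \frac{u-v}2,\ z\right)\in\R^{r,r},
\]
where the coordinates before the semicolon are positive and those after it are negative. It pulls the ambient metric back to $\sum_idu_i\,dv_i=g$. It is an embedding of $\mathcal U$, because a linear projection recovers $z$. This completes the proof.
\end{proof}

\end{document}
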